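\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\ab}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]

\title{The limit of large mass monopoles of arbitrary charge}
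\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $\SU(2)$ monopoles of large mass $m$ on an asymptotically conical
$3$-manifold with one end, without fixing the charge $k$. We show that the
mass-renormalized energy is within $O(k^2m^{-1}\log m)$ of a sum of $k$ point
masses at zeros of the Higgs field, a rate which is optimal for
$k\le m^{1-\epsilon}$. We find the exact range of charges for which the
conclusions of the fixed charge theorem of Fadel and Oliveira persist: energy
quantization and the cluster decomposition hold for $k=o(m)$, the blow-up set
equals the zero set for $k=O(\sqrt m)$, and there is no diffuse energy for
$k=o(\sqrt m)$.

We then determine which limits occur, with no assumption on the topology. For
bounded charge they are the divisors satisfying an Abel-type condition. For
charges diverging at any prescribed rate they form an explicit class of
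superharmonic functions. In particular, the limits of $|\Phi|/m$ are exactly the
subharmonic functions with values in $[0,1]$. This proves Bolognesi's magnetic
bag conjecture for arbitrary nonnegative charge distributions on all such
manifolds.
\end{abstract}

\maketitle
\tableofcontents

%=====================================================================
\section{Introduction}

Let $(X^3,g)$ be an oriented asymptotically conical (AC) Riemannian
$3$-manifold with one end. We work on the trivial $\SU(2)$-bundle, which is the
only one up to isomorphism, and put $\langle a,b\rangle=-2\operatorname{tr}(ab)$
on $\mathfrak{su}(2)$. A \emph{monopole} is a connection $A$ together with a
Higgs field $\Phi$ solving the Bogomolny equation
\begin{equation}
 *F_A=d_A\Phi .
\end{equation}
We always assume $0<\|d_A\Phi\|_{L^2}<\infty$. By
\cite[Theorems 1.1 and 1.4]{Fad23}, a monopole has a \emph{mass} $m>0$,
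determined by $m-|\Phi|\in L^6$. One has $|\Phi|\le m$, and $|\Phi|\to m$
uniformly at infinity. The \emph{charge}
\begin{equation}\label{eq:charge}
 k:=\frac1{4\pi m}\int_X\langle F_A\wedge d_A\Phi\rangle
\end{equation}
is a positive integer, equal to the degree of $\Phi/|\Phi|$ on distant
cross-sections of the end. Thus the \emph{mass-renormalized energy}
$\mu:=m^{-1}|d_A\Phi|^2\,\vol_g$ has total mass $4\pi k$.

Consider monopoles $(A_i,\Phi_i)$ of charges $k_i$ and masses $m_i\to\infty$.
Put $\Theta(x):=\lim_{r\to0}\liminf_i\mu_i(B_r(x))\in[0,\infty]$, and define the
\emph{blow-up set}, its part of infinite weight, and the \emph{zero set} by
\[
 S:=\{\Theta>0\},\qquad S_\infty:=\{\Theta=\infty\},\qquad
 Z:=\bigcap_{n\ge1}\overline{\bigcup_{i\ge n}\Phi_i^{-1}(0)} .
\]
When $k_i=k$ is fixed, Fadel and Oliveira \cite[Theorem 1.1]{FO} proved that,
along a subsequence,
\begin{equation}\label{eq:FO}
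 S=Z\ \text{ is finite},\qquad \mu_i\wto4\pi\sum_{x\in S}K_x\delta_x ,
\end{equation}
where $K_x$ is the total charge of a finite cluster of mass one Euclidean
monopoles forming at $x$. Fadel \cite{Fad26} then showed that away from $S$ the
fields abelianize and $m_i-|\Phi_i|\to4\pi\sum K_xG_x$, where $G_x=G(\cdot,x)$
is the Green function. Both theorems are proved by compactness at fixed $k$, and
they give no rate in \eqref{eq:FO}.

In the converse direction, Oliveira \cite{Oli16} constructed monopoles
concentrating at $k$ given points when $b_2(X)=0$. For $k$ comparable to $m$ on
$\R^3$, Bolognesi \cite{Bol06} predicted limits of another kind, the magnetic
bags; a precise conjecture is stated in \cite{HPS12}. Taubes \cite{Tau14}
constructed solutions resembling a spherical bag. Recently Sun and Wang
\cite{SW26} proved the conjecture for nonnegative charges carried by finitely
many nested smooth equipotential surfaces in $\R^3$.

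The aim of this paper is to remove the restriction on the charge from
\eqref{eq:FO} and to prove a converse. Our first result is an effective form of
\eqref{eq:FO}, and of the scalar convergence in \cite{Fad26}, with constants
independent of $k$.

\begin{theorem}\label{thm:A}
There are $m_0,C>0$, depending only on $(X,g)$, such that every monopole of mass
$m\ge m_0$ and charge $k\le m$ has Higgs zeros $z_1,\dots,z_k$, possibly
repeated, with the following properties. Set $\ell:=Ckm^{-1}\log m$.
\begin{enumerate}
\item[(a)] Every zero of $\Phi$ is within distance $\ell$ of some $z_j$.
\item[(b)] For every Lipschitz function $f$ with $|f|\le1$ and $|df|\le1$,
\[
 \Big|\int_Xf\,d\mu-4\pi\sum_{j=1}^kf(z_j)\Big|\le C\,\frac{k^2\log m}{m}.
\]
\item[(c)] If $d_x:=\min\{1,\min_jd(x,z_j)\}\ge2\ell$, then for $s=0,1$,
\[
 \Big|\nabla^s\Big(m-|\Phi|-4\pi\sum_{j=1}^kG_{z_j}\Big)\Big|(x)
 \le C\,\frac{k^2\log m}{m\,d_x^{2+s}} .
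\]
\end{enumerate}
\end{theorem}

For sequences, different parts of \eqref{eq:FO} survive in different ranges.

\begin{theorem}\label{thm:B}
Suppose that $m_i\to\infty$ and $k_i=o(m_i)$. Along a subsequence,
$U:=X\setminus S_\infty$ is open and the following hold.
\begin{enumerate}
\item[(a)] $S\cap U=Z\cap U$, and this set is locally finite in $U$. In
particular, $Z\subset S$.
\item[(b)] For each $x\in S\cap U$ there are finitely many sequences of zeros
$p_{i,\beta}\to x$, with $m_id(p_{i,\beta},p_{i,\gamma})\to\infty$ for
$\beta\ne\gamma$, about which the rescalings by $m_i$ converge to mass one
Euclidean monopoles. If $K_x\ge1$ is the sum of their charges, then
\[
 \mu_i\wto4\pi\sum_{x\in S\cap U}K_x\delta_x+|\alpha|^2\,\vol_g
 \qquad\text{on }U,
\]
where the closed and coclosed $1$-form $\alpha$ is the weak limit of
$-m_i^{-1/2}d|\Phi_i|$.
\item[(c)] If $k_i=O(\sqrt{m_i})$, then $S=Z$.
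\item[(d)] If $k_i=o(\sqrt{m_i})$, then $\alpha=0$.
\end{enumerate}
None of the three growth conditions on $k_i$ can be weakened.
\end{theorem}

For bounded charges $S_\infty=\varnothing$, and we recover
\cite[Theorem 1.1]{FO}. The last sentence of Theorem~\ref{thm:B} is made precise
in Sections~\ref{ss:sqrt} and~\ref{ss:bag}.

We next describe all the limits which occur. We use $\Delta=d^*d$, and write
$G\sigma$ for the Green potential of a nonnegative Radon measure $\sigma$.
Define
\begin{align*}
 \mathcal P_0&:=\{G\sigma:\ \sigma(X)\le4\pi\},\\
 \mathcal P_\kappa&:=\{G\sigma:\ \sigma(X)\le4\pi\kappa,\ G\sigma\le1\}
 \qquad(0<\kappa<\infty),\\
 \mathcal P_\infty&:=\{v\text{ superharmonic on }X:\ 0\le v\le1\}.
\end{align*}

\begin{theorem}\label{thm:C}
Let $m_i\to\infty$, and let $k_i\to\infty$ be integers with
$k_i/m_i\to\kappa\in[0,\infty]$. Put $a_i:=k_i$ if $\kappa=0$, and $a_i:=m_i$
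otherwise. For monopoles of masses $m_i$ and charges $k_i$, write
$v_i:=(m_i-|\Phi_i|)/a_i$.
\begin{enumerate}
\item[(a)] For any such monopoles, a subsequence of $v_i$ converges in
$W^{1,1}_\loc(X)$ to some $v\in\mathcal P_\kappa$. Whenever $v_i\to v$, the
measures $\mu_i/a_i$ converge to $\Delta v$ if $\kappa=0$, and to
$\Delta(v-\frac12v^2)$ if $\kappa>0$.
\item[(b)] Conversely, let $v\in\mathcal P_\kappa$. For all large $i$ there are
monopoles of mass $m_i$ and charge $k_i$ such that $Z=\supp\Delta v$ and
$v_i\to v$ in $W^{1,1}_\loc(X)$ and in $C^\infty_\loc(X\setminus Z)$.
\end{enumerate}
\end{theorem}

Since $\langle F_A,\Phi/|\Phi|\rangle=*d|\Phi|$, the longitudinal curvatures,
divided by $a_i$, converge to $-{*dv}$. After absorbing the coupling constant
into the fields, the main theorem of \cite{SW26} is the case of (b) in which
$X=\R^3$ and $1-v$ is the Higgs profile of an iterated bag. Part (b) also covers
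volume distributions, discs, and singular or noncompact supports.

\begin{corollary}\label{cor:main}
The $L^1_\loc$ limits of $|\Phi_i|/m_i$, over all sequences of monopoles on $X$
with $m_i\to\infty$, are exactly the subharmonic functions $X\to[0,1]$.
Moreover, there are $k_1$ and $m_1$ such that $X$ carries a monopole of charge
$k$ and mass $m$ for all $k\ge k_1$ and $m\ge m_1$.
\end{corollary}

For bounded charge the topology of $X$ does restrict the limits. In
Section~\ref{sec:prelim} we define an Abel map $\ab$ from $X$ to a torus of
dimension $b_2(X)$, which integrates the $L^2$ harmonic $1$-forms from infinity
to a point.

\begin{theorem}\label{thm:D}
There is an integer $k_X\ge0$, equal to $0$ if $b_2(X)=0$, such that the
following hold for every finite sum $D=\sum K_x\delta_x$ with $K_x\in\Z_{>0}$.
\begin{enumerate}
\item[(a)] If $\mu_i\wto4\pi D$ for monopoles of fixed charge and masses
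$m_i\to\infty$, then $\sum K_x\ab(x)=0$.
\item[(b)] Suppose that $\sum K_x\ab(x)=0$. Let $k\ge k_X+\sum K_x$ be a positive
integer and let $m_i\to\infty$. Then for all large $i$ there are monopoles of
charge $k$ and mass $m_i$ with $\mu_i\wto4\pi D$.
\end{enumerate}
\end{theorem}

\begin{remark}
We show that the rate in Theorem~\ref{thm:A}(b) is optimal only for
$k\le m^{1-\epsilon}$; we do not know whether $\log m$ can be replaced there by
$\log(2m/k)$. We do not determine the least possible $k_X$. Our arguments use
the first order equation, and say nothing about the other Yang--Mills--Higgs
critical points considered in \cite[Theorem 1.2]{FO}.
\end{remark}

The paper is arranged as follows. Section~\ref{sec:prelim} contains the linear
theory on $X$. In Section~\ref{sec:examples} we state a gluing theorem whose
constants do not depend on the number of monopoles, and give the examples
showing sharpness. Theorem~\ref{thm:A} is proved in
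Section~\ref{sec:estimates}. In place of the $\eps$-regularity and transverse
Bochner estimates of \cite{FO,Fad26}, we use a flux inequality for the measure
$-\Delta|\Phi|$, which comes from the closedness of 't~Hooft's $2$-form
\cite{tH74}. Section~\ref{sec:bubbling} combines this inequality with the moving
centre extraction of \cite{FO} to prove Theorem~\ref{thm:B}.

The gluing theorem is proved in Section~\ref{sec:gluing}. The approximate
solution is that of Taubes \cite{JT80,Tau14}, also used in \cite{Oli16,SW26},
and the function space is the one in \cite{Tau83,Flo95}. The new step is a right
inverse of the linearization which is bounded uniformly in $k$, in the presence
of Ricci curvature and cohomology. Theorem~\ref{thm:C} is deduced in
Section~\ref{sec:measures}. As in \cite{SW26}, we first treat limits whose Higgs
profile is strictly positive and then argue diagonally.
Section~\ref{sec:abel} proves Theorem~\ref{thm:D}.

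%=====================================================================
\section{Preliminaries}\label{sec:prelim}

\begin{definition}
A complete connected $(X^3,g)$ is \textbf{AC with one end} if, outside a compact
set, it is diffeomorphic to $(1,\infty)_r\times N$ with $N$ closed and connected,
and $|\nabla^j(g-g_C)|=O(r^{-\tau-j})$ for all $j\ge0$. Here $\tau>0$ and
$g_C=dr^2+r^2g_N$. We fix a smooth function $\rho\ge1$ equal to $r$ far out, and
put $N_r:=\{\rho=r\}$.
\end{definition}

We use the standard estimates (see \cite{vC09} and \cite[Section 2]{Fad23})
\begin{equation}\label{eq:basic}
 \vol B_r(x)\le Cr^3,\qquad 0<G(x,y)\le\frac C{d(x,y)},\qquad
 \|f\|_6\le C\|df\|_2\quad(f\in C_c^\infty).
\end{equation}
For a finite measure $\sigma$ and $s>0$ one has
\begin{equation}\label{eq:levels}
 \vol\{G\sigma>s\}\le C\big(\sigma(X)/s\big)^3,\qquad
 \int_{\{G\sigma\le s\}}|dG\sigma|^2\le s\,\sigma(X).
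\end{equation}
The first holds because the $G_y$ are bounded in weak $L^3$. The second follows
on testing $\Delta G\sigma=\sigma$ with $\min\{G\sigma,s\}$.

Let $r=d(\cdot,p)$. Hadamard's parametrix gives $4\pi G_p=u_1/r+u_2$ near $p$,
with $u_1,u_2$ smooth and $u_1=1+O(r^2)$. For small $c$, the balls
$B_{c\rho(p)}(p)$ have uniformly bounded geometry in the metric $\rho(p)^{-2}g$.
Hence on these balls
\begin{equation}\label{eq:hadamard}
 |4\pi G_p-r^{-1}|\le C\rho(p)^{-1},\qquad
 |d(4\pi G_p-r^{-1})|\le C\rho(p)^{-2}.
\end{equation}

Let $\cH$ be the space of closed and coclosed $1$-forms in $L^2$, with the $L^2$
inner product. The map $\omega\mapsto[*\omega]$ is an isomorphism
$\cH\to H^2(X;\R)$, by \cite[Theorem 1A]{HHM04} and the quasi-isometry
invariance of reduced $L^2$ cohomology. Elements of $\cH$ tend to zero at
infinity, and a nonzero one cannot vanish on an open set. We write $\dot H^1$
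for the completion of the compactly supported forms in the norm
$\|\nabla\cdot\|_2$.

\begin{lemma}\label{lem:hodge}
Every smooth exact $2$-form $\gamma\in L^2$ has a smooth primitive
$\alpha\in\dot H^1$, linear in $\gamma$, with $\|\nabla\alpha\|_2\le C\|\gamma\|_2$.
Consequently, every $1$-form $\beta\in L^2$ can be written as
\[
 \beta=*d\alpha-d\varphi+\omega,\qquad
 \|\nabla\alpha\|_2+\|d\varphi\|_2+\|\omega\|_2\le C\|\beta\|_2,
\]
with $\alpha,\varphi\in\dot H^1$ and $\omega\in\cH$.
\end{lemma}

\begin{proof}
Fix a large $R$. Hodge theory on $\{\rho\le R\}$ gives a primitive $\alpha_1$
there, of $W^{1,2}$ norm at most $C\|\gamma\|_2$. Extend it over the end as the
family of forms on $N$
\[
 \alpha_1(r)=\alpha_1|_{N_R}+\int_R^r\iota_{\partial_r}\gamma\,ds .
\]
Then $d\alpha_1=\gamma$ weakly on $X$. Hardy's inequality gives
\[
 \int_R^\infty r^{-2}\|\alpha_1(r)\|^2_{L^2(N)}\,dr
 \le C\|\alpha_1(R)\|^2_{L^2(N)}
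 +C\int_R^\infty\|\iota_{\partial_r}\gamma\|^2_{L^2(N)}\,dr ,
\]
so $\|\alpha_1/\rho\|_2\le C\|\gamma\|_2$. Let $\alpha$ be the weak primitive of
$\gamma$ which minimizes $\|\alpha/\rho\|_2$. It is linear in $\gamma$ and
satisfies $d^*(\rho^{-2}\alpha)=0$. So it is smooth, and
$|d^*\alpha|\le C|\alpha|/\rho$. Since $|\Ric|\le C\rho^{-2}$, the Bochner
formula with cutoffs yields $\alpha\in\dot H^1$ and
$\|\nabla\alpha\|_2\le C(\|\gamma\|_2+\|\alpha/\rho\|_2)$. The last assertion
follows from the decomposition
$L^2=\overline{*dC_c^\infty}\oplus\overline{dC_c^\infty}\oplus\cH$.
\end{proof}

Let $\Lambda\subset\cH$ be the lattice of forms $\omega$ such that $*\omega$ has
integer periods. The closed form $*dG_x$ on $X\setminus\{x\}$ has period $-1$
around $x$, and $H_2(X\setminus\{x\};\Z)\cong H_2(X;\Z)\oplus\Z$. This justifies
the following definition; compare Hitchin \cite{Hit01} for closed manifolds.

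\begin{definition}
The \textbf{Abel map} $\ab\colon X\to\cH/\Lambda$ sends $x$ to the class of those
$\omega$ for which $*(dG_x+\omega)$ has integer periods on $X\setminus\{x\}$.
\end{definition}

\begin{lemma}\label{lem:abel}
The map $\ab$ is smooth, it is $O(\rho^{-1})$ at infinity, and
$\langle d\ab_x(Y),\beta\rangle=\beta_x(Y)$ for $\beta\in\cH$ and $Y\in T_xX$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a closed oriented surface, and $\beta_\Sigma$ a Poincar\'e dual
closed $1$-form supported near it. Put $\varphi=G(d^*\beta_\Sigma)=O(\rho^{-1})$
and $\beta=\beta_\Sigma-d\varphi\in\cH$. For $x\notin\supp\beta_\Sigma$,
\[
 \int_\Sigma*(dG_x+\omega)=\int_X\beta_\Sigma\wedge*(dG_x+\omega)
 =\varphi(x)+\langle\omega,\beta\rangle .
\]
So $\langle\ab,\beta\rangle\equiv-\varphi$ modulo $\Z$ near $x$, where
$-d\varphi=\beta$. As $\Sigma$ runs through generators of $H_2(X;\Z)$ missing
$x$, the forms $\beta$ generate the lattice dual to $\Lambda$.
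\end{proof}

\noindent\textbf{Conventions.}
Constants $c,C>0$ depend only on $(X,g)$ and on data explicitly fixed in an
argument. They never depend on $k$ or $m$. We write $\|\cdot\|_p$ for the $L^p$
norm and $\{\cdot,\cdot\}$ for a universal bilinear expression.
\emph{Rescaling by the mass} replaces $(g,A,\Phi)$ by $(m^2g,A,\Phi/m)$; this
preserves the Bogomolny equation and the measure $\mu$. Measures converge
against $C^0_c$. Closed sets $F_i$ \emph{converge locally} if the functions
$\min\{1,\dist(\cdot,F_i)\}$ converge locally uniformly.

%=====================================================================
\section{Motivating examples}\label{sec:examples}

We first state the gluing theorem, whose proof is in Section~\ref{sec:gluing}.
The three examples after it are not used in later sections.

\subsection{Gluing an arbitrary number of BPS monopoles}

The charge one BPS monopole of mass $\lambda$ on $\R^3$ has, away from the
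origin, the form \cite[Chapter IV]{JT80}
\begin{equation}\label{eq:BPS}
 \big(A^E+W,\ (\lambda\coth\lambda r-r^{-1})\,n\big),\qquad
 |W|=\frac{\sqrt2\,\lambda}{\sinh\lambda r}.
\end{equation}
Here $n$ is a unit section, $d_{A^E}n=0$, and $F_{A^E}=*_Ed(-r^{-1})\,n$.

Given $m$ and distinct points $p_1,\dots,p_k\in X$, put $d_{jl}=d(p_j,p_l)$,
$\rho_j=\rho(p_j)$, and
\[
 h^D:=m-4\pi\sum_jG_{p_j},\qquad
 m_j:=\lim_{x\to p_j}\big(h^D(x)+d(x,p_j)^{-1}\big).
\]

\begin{definition}\label{def:adm}
Let $0<\delta<1$. The points $p_j$, together with radii $r_j>0$ and a form
$\omega\in\cH$, are \textbf{$\delta$-admissible} if, for all $j$,
\begin{enumerate}
\item[(i)] $\|\omega\|_2\le m$, and $-\omega/4\pi$ represents $\sum_l\ab(p_l)$;
\item[(ii)] $m_j\ge\delta m$ and $\sum_{l\ne j}d_{jl}^{-1}\le m/\delta$;
\item[(iii)] $\rho_j^{-2}+\sum_{l\ne j}\big(d_{jl}^{-2}+d_{jl}^{-1}\rho_j^{-1}\big)
+\sup_{B_{r_j}(p_j)}|\omega|\le r_j^{-2}$.
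\end{enumerate}
The \textbf{size} of these data is $\eps:=\big(\sum_j(mr_j)^{-3}\big)^{1/2}$.
\end{definition}

Let $B_j$ be the ball of radius $(mr_j)^{1/3}/m$ about $p_j$. We define model
functions $\bar h$ and $\bar b$. On $B_j$ they are the radial functions $|\Phi|$
and $|d_A\Phi|$ of the BPS monopole of mass $m_j$. Elsewhere they are $h^D$ and
$|dh^D|$.

\begin{theorem}\label{thm:glue}
There are $\eps_0,m_0,C>0$, depending only on $g$ and $\delta$, with the
following property. To all $\delta$-admissible data with $m\ge m_0$ and
$\eps\le\eps_0$ one can associate $\hat\omega\in\cH$ with
$\|\hat\omega-\omega\|_2\le Cm^{1/2}\eps$, in such a way that if $\hat\omega=0$,
then there is a monopole of mass $m$ and charge $k$ satisfying:
\begin{enumerate}
\item[(a)] each ball $B_{2/(\delta m)}(p_j)$ contains a zero of $\Phi$, and
$|\Phi|\ge\delta m/4$ outside these balls;
\item[(b)] $\big\||\Phi|-\bar h\big\|_6+\big\||d_A\Phi|-\bar b\big\|_2
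\le Cm^{1/2}\eps$.
\end{enumerate}
Suppose moreover that the $p_j$ and $\omega$ depend smoothly on a parameter in a
closed ball, that the $r_j$ are fixed, and that the $B_{2r_j}(p_j)$ stay in fixed
disjoint embedded closed balls $B_j'$. Then $\hat\omega$ may be taken continuous
in the parameter.
\end{theorem}

On $\R^3$ we have $\cH=0$, so the condition $\hat\omega=0$ is automatic.

\subsection{The rate of concentration}

Fix $0<\epsilon<1$, let $k\le m^{1-\epsilon}$, and put $a=m^{-\epsilon/2}$.
Choose $k$ points in $B_a(0)\subset\R^3$ at mutual distances at least
$cak^{-1/3}$. Then $\sum_{l\ne j}d_{jl}^{-s}\le Cka^{-s}$ for $s=1,2$. For large
$m$ the points are $\frac12$-admissible with $r_j=cak^{-1/2}$, and
$\eps^2\le Ck^{5/2}(ma)^{-3}\to0$. The zeros of the resulting monopole lie in
$B_{2a}(0)$, and Theorem~\ref{thm:A}(c) gives
$\big|d|\Phi|\big|\ge k/(2|x|^2)$ for $\sqrt a\le|x|\le1$. The function
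$f=\min\{1,\dist(\cdot,B_{2a}(0))\}$ vanishes at every zero, whereas
\[
 \int f\,d\mu\ge c\,\frac{k^2}m\int_{\sqrt a}^1\frac{dr}r
 \ge c\,\epsilon\,\frac{k^2\log m}m .
\]
Thus Theorem~\ref{thm:A}(b) is optimal in both $k$ and $m$ in this range.

\subsection{Diffuse energy, and blow-up away from the zeros}\label{ss:sqrt}

Let $X$ be arbitrary. Suppose that $k_i=o(m_i)$ and
$k_i/\sqrt{m_i}\to\lambda\in(0,\infty]$, and apply Theorem~\ref{thm:C}(b) to
$v=4\pi G_x$. Then $Z=\{x\}$ and $\mu_i\ge k_i^2m_i^{-1}|dv_i|^2\,\vol_g$. If
$\lambda=\infty$, then $S=X$, since $dG_x\ne0$ on a dense set. If
$\lambda<\infty$, then $\alpha=4\pi\lambda\,dG_x\neq0$. So the hypotheses of
Theorem~\ref{thm:B}(c) and (d) are sharp.

\subsection{A monopole inside a magnetic bag}\label{ss:bag}

Let $X=\R^3$ and $k_i/m_i\to\kappa\in(0,\infty]$. Fix $0<a<\min\{\kappa,1\}$ and
$0<s<1$, omit the index $i$, and put $k'=\lfloor(1-s)am\rfloor$. By \cite{BRV15}
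there are $k'$ points on $\partial B_a(0)$, at mutual distances at least
$c/\sqrt{k'}$, over which every spherical harmonic of degree between $1$ and
$c\sqrt{k'}$ sums to zero. Add the origin. Then add $k-k'-1$ points so remote
from these and from one another that, with very large radii $r_j$, they
contribute negligibly to $\eps$ and to the sums in Definition~\ref{def:adm}.

For the first $k'+1$ points, equidistribution and separation give
$m_j=(s+o(1))m$ and $\sum_{l\ne j}d_{jl}^{-2}\le Cm\log m$. The data are
therefore $\frac s2$-admissible with $r_j=c(m\log m)^{-1/2}$ for these points,
and $\eps^2\le Cm^{-1/2}(\log m)^{3/2}\to0$. Expanding in spherical harmonics,
we find $|dh^D|=|x|^{-2}+o(1)$ on $B_{a/3}(0)$. Theorem~\ref{thm:glue} now gives
monopoles with
\[
 0\in Z,\qquad \mu_i\wto4\pi s\,\delta_0\quad\text{on }B_{a/3}(0).
\]
So the weights need not be quantized. Letting $s\to0$ slowly with $i$ produces a
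sequence with $0\in Z\setminus S$. Thus both (a) and (b) of Theorem~\ref{thm:B}
require $k_i=o(m_i)$.

%=====================================================================
\section{Charge independent estimates and the Higgs zeros}\label{sec:estimates}

Let $(A,\Phi)$ be a monopole of mass $m\ge1$ and charge $k$. Put $h=|\Phi|$ and
$w=m-h$, and let $n=\Phi/h$ where $h>0$. As $\Delta_A\Phi=0$, the function $w$ is
superharmonic. We call
\[
 \nu:=\Delta w\ge0
\]
the \emph{charge measure}. Since $w\to0$ at infinity, $w=G\nu$. Where $h>0$ we
have $\nu=h|d_An|^2\,\vol_g$. The identity $\Delta h^2=-2|d_A\Phi|^2$ reads
\begin{equation}\label{eq:munu}
 m\mu=|dw|^2\,\vol_g+h\nu=m\nu-\tfrac12\Delta(w^2).
\end{equation}
Let $\chi_R$ be a cutoff equal to $1$ on $\{\rho\le R\}$ and to $0$ on
$\{\rho\ge2R\}$, with $|d\chi_R|\le C/R$. Then $\|d\chi_R\|_3\le C$, so
$\int w|dw||d\chi_R|\to0$ as $R\to\infty$. Testing \eqref{eq:munu} with $\chi_R$
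therefore gives $\nu(X)=4\pi k$.

\begin{lemma}\label{lem:grad}
For every $j\ge1$ we have $|\nabla_A^j\Phi|\le C_jm^{j+1}$.
\end{lemma}

\begin{proof}
Rescale by the mass, so that $h\le1$, and put $u=|d_A\Phi|^2$. Testing
$\Delta h^2=-2u$ with a cutoff bounds $u$ in $L^1$ on all balls of a fixed
radius. The Bochner inequality \cite[Lemma 5.1]{FO} states that
$\Delta u\le C(1+u^{1/2})u$. The coefficient $1+u^{1/2}$ is bounded in $L^2$ on
these balls, and $2>3/2$, so Moser iteration bounds $u$. Coulomb gauges
\cite{Uhl82} and elliptic estimates give the higher derivatives.
\end{proof}

\begin{lemma}[Flux inequality]\label{lem:flux}
There is an additive integer valued function $K$ on the open and closed subsets
of $\Phi^{-1}(0)$, with $K(\Phi^{-1}(0))=k$, such that
\begin{equation}\label{eq:flux}
 \Big|\int\chi\,d\nu-4\pi K(\mathcal Z)\Big|\le\int\frac{|d\chi|}{2h}\,d\nu
\end{equation}
whenever $\chi$ is Lipschitz, compactly supported, equal to $1$ near
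$\mathcal Z$, and equal to $0$ near $\Phi^{-1}(0)\setminus\mathcal Z$.
\end{lemma}

\begin{proof}
On $\{h>0\}$ the connection $A-[n,d_An]$ preserves $n$. Its curvature is
$\mathcal Fn$, where
\begin{equation}\label{eq:thooft}
 \mathcal F=\langle F_A,n\rangle-J=*dh-J,\qquad
 J:=\tfrac12\langle n,[d_An\wedge d_An]\rangle .
\end{equation}
The form $\mathcal F/4\pi$ is the Chern form of an eigenline bundle of $n$, so
it is closed and has integer periods. The norm $|J|$ is the product of the two
singular values of $d_An\colon TX\to n^\perp$. Hence
\begin{equation}\label{eq:J}
 |J|\,\vol_g\le\tfrac12|d_An|^2\,\vol_g=\nu/(2h).
\end{equation}
Define $4\pi K(\mathcal Z)=-\int d\chi\wedge\mathcal F$. As $\mathcal F$ is
closed, this is independent of $\chi$ and additive in $\mathcal Z$. For smooth
$\chi$ it is the period of $\mathcal F$ on a regular level set with value in
$(0,1)$, so $K(\mathcal Z)\in\Z$. Now
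\[
 \int\chi\,d\nu=-\int d\chi\wedge*dh=4\pi K(\mathcal Z)-\int d\chi\wedge J,
\]
which proves \eqref{eq:flux}. Taking $\chi=\chi_R$ with $R\to\infty$ gives
$K(\Phi^{-1}(0))=k$.
\end{proof}

\begin{corollary}\label{cor:decay}
Suppose that $h\ge\delta m$ on an open set $V$, and let
$V_t=\{\dist(\cdot,X\setminus V)>t\}$. Then $\nu(V_t)\le e^{-2\delta mt}\nu(V)$.
\end{corollary}

\begin{proof}
Let $\chi$ be the function of $\dist(\cdot,X\setminus V)$ which rises linearly
from $0$ to $1$ between the levels $s\ge0$ and $s+b$. Apply \eqref{eq:flux} to
$\chi\chi_R$, with $\mathcal Z=\varnothing$, and let $R\to\infty$. This gives
$2\delta mb\,\nu(V_{s+b})\le\nu(V_s)-\nu(V_{s+b})$. Iterating with $b=t/j$, we
get $\nu(V_t)\le(1+2\delta mt/j)^{-j}\nu(V)$. Let $j\to\infty$.
\end{proof}

\begin{lemma}\label{lem:compare}
If $k\le m$, $|f|\le1$ and $|df|\le1$, then
$\big|\int f\,d(\mu-\nu)\big|\le Ck^2m^{-1}\log(2m/k)$.
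\end{lemma}

\begin{proof}
Testing $\Delta w=\nu$ with $f\,(w-k)_+$ and using \eqref{eq:munu}, we find
\[
 m\int f\,d(\mu-\nu)=\int_{\{w\le k\}}f|dw|^2-\int f\min\{w,k\}\,d\nu
 -\int(w-k)_+\langle dw,df\rangle .
\]
By \eqref{eq:levels}, each of the first two terms has absolute value at most
$4\pi k^2$. Also by \eqref{eq:levels},
\[
 \int_{\{s<w\le2s\}}w|dw|\le Cs\,(ks)^{1/2}(k/s)^{3/2}=Ck^2 .
\]
Sum this over the values $s=2^jk\le m$, $j\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\mathcal B=\{h\le m/2\}$, a nonempty compact set. Put
$\varsigma=\dist(\cdot,\mathcal B)$ and $t=12m^{-1}\log m$. For $m\ge m_0$,
Corollary~\ref{cor:decay} gives
\begin{equation}\label{eq:tail}
 \nu\{\varsigma>t\}\le4\pi km^{-12}\le m^{-10}.
\end{equation}
Let $\Omega_a$ be the finitely many components of $\{\varsigma<2t\}$.

\emph{Step 1: $\operatorname{diam}\Omega_a\le Ckt$.}
Suppose that $\operatorname{diam}\Omega_a>5t(M-1)$ for an integer $M\ge1$. By
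connectedness there are $x_0,\dots,x_{M-1}\in\Omega_a$ with $d(x_0,x_l)=5tl$.
Choose $y_l\in\mathcal B$ within $2t$ of $x_l$, so that
$d(y_l,y_{l'})\ge t|l-l'|$. By Lemma~\ref{lem:grad}, $w\ge m/4$ on
$B_{c/m}(y_l)$. For any $y\in X$, the mean of $G_y$ over this ball is at most
$C\min\{m,d(y,y_l)^{-1}\}$. If $y_{l_0}$ is closest to $y$, then
$d(y,y_l)\ge t|l-l_0|/2$. Summing the means of $w=G\nu$ over $l$, we obtain
\[
 Mm/4\le Ck\big(m+t^{-1}\log 2M\big),\qquad\text{so}\qquad
 M\le Ck\Big(1+\frac{\log2M}{\log m}\Big).
\]
Since $k\le m$, this implies first $M\le Cm^2$, and then $M\le Ck$.

\emph{Step 2: the charges of the components.}
Let $\chi_a=\min\{1,2-\varsigma/t\}$ on $\Omega_a$, extended by zero, and let
$K_a=K(\Phi^{-1}(0)\cap\Omega_a)$. By \eqref{eq:flux} and \eqref{eq:tail},
\begin{equation}\label{eq:Ka}
 \sum_a\Big|\int\chi_a\,d\nu-4\pi K_a\Big|\le m^{-10}.
\end{equation}
Thus $K_a\ge0$, and $\sum K_a=k$. If $K_a>0$, then $\Omega_a$ contains a zero. We
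choose one and list it $K_a$ times. This defines $z_1,\dots,z_k$.

If $K_a=0$, we claim that $h>m/4$ on $\Omega_a$. Otherwise $w\ge5m/8$ on a ball
$B\subset\Omega_a$ of radius $c/m$. The function $w-G(\nu|_{\Omega_a})$ is
harmonic on $\Omega_a$ and is at most $m/2$ near its boundary. Hence
$G(\nu|_{\Omega_a})\ge m/8$ on $B$, and averaging over $B$ gives
$\nu(\Omega_a)\ge c$. But $\nu(\Omega_a)\le2m^{-10}$ by \eqref{eq:tail} and
\eqref{eq:Ka}. This proves the claim, and with Step~1 it proves (a).

\emph{Step 3: the estimates.}
By Step~2, Lemma~\ref{lem:grad}, and $h|d_An|^2\le|d_A\Phi|^2/h$, we have
\begin{equation}\label{eq:split}
 \nu=\sum_{K_a>0}\chi_a\nu+\nu',\qquad \nu'(X)\le2m^{-10},\qquad
 0\le\nu'\le Cm^3\,\vol_g .
\end{equation}
Step~1 and \eqref{eq:Ka} then give $|\int f\,d\nu-4\pi\sum f(z_j)|\le Ck^2t$.
Together with Lemma~\ref{lem:compare}, this is (b).

For (c), insert \eqref{eq:split} in $w=G\nu$. Interior estimates give
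$|\nabla_y\nabla^s_xG(x,y)|\le Cd_x^{-2-s}$ for $y\in B_\ell(z_j)$. So the first
sum in \eqref{eq:split} contributes $4\pi\sum\nabla^sG_{z_j}(x)$ up to an error
$Ck\ell d_x^{-2-s}$. Splitting the integral at distance $m^{-4}$ from $x$ gives
$|\nabla^sG\nu'|\le Cm^3m^{-4}+Cm^8m^{-10}\le C/m$.
\end{proof}

%=====================================================================
\section{Bubbling}\label{sec:bubbling}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Pass to a subsequence along which the sets $\Phi_i^{-1}(0)$ converge locally,
and $\mu_i(V)$ converges in $[0,\infty]$ for every $V$ in a countable base. Then
$\Theta$ and $Z$ are unchanged by further extractions, $U$ is open, and the
$\mu_i$ are locally bounded on $U$. By a diagonal argument it suffices to prove
(a), (b) and (d) on a small ball $B_r=B_r(x_0)$ with $\mu_i(B_{4r})\le M$.
Constants may now depend on $r$ and $M$.

\emph{Step 1: bubbles.}
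The mean $\bar w_i$ of $w_i=G\nu_i$ over $B_{4r}$ is $O(k_i)=o(m_i)$. The
Sobolev--Poincar\'e inequality gives
\begin{equation}\label{eq:L6}
 \|w_i-\bar w_i\|_{L^6(B_{4r})}\le Cm_i^{1/2}.
\end{equation}
Let $y_i\in B_{3r}$ satisfy $w_i(y_i)\ge\eta m_i$ for a fixed $\eta>0$, and
rescale by the mass about $y_i$. By Lemma~\ref{lem:grad}, a subsequence
converges modulo gauge, smoothly on compact sets, to a solution
$(A_\infty,\Phi_\infty)$ on $\R^3$ of energy at most $M$. By \eqref{eq:L6},
$1-|\Phi_\infty|\in L^6$, while $|\Phi_\infty(0)|\le1-\eta$. So the limit is a
monopole of mass one and of some charge $q\ge1$. Its degree on large spheres is
$q$, so $\Phi_i$ has a zero $p_i$ with $d(p_i,y_i)=O(m_i^{-1})$. The rescaled
energy and charge measures converge to those of the limit, so
\begin{equation}\label{eq:bubble}
 \lim_{R\to\infty}\lim_{i\to\infty}\mu_i(B_{R/m_i}(p_i))
 =\lim_{R\to\infty}\limsup_{i\to\infty}\nu_i(B_{R/m_i}(p_i))=4\pi q .
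\end{equation}

Repeat this extraction as long as some subsequence admits such points $y_i$, for
some $\eta>0$, whose distance from the centres already chosen is much larger
than $m_i^{-1}$. By \eqref{eq:bubble} the process stops after at most $M/4\pi$
steps. We obtain zeros $p_{i,\beta}\to x_\beta$ and charges $q_\beta$ with the
following property, where $V_{i,R}=\bigcup_\beta B_{R/m_i}(p_{i,\beta})$:
\begin{equation}\label{eq:exhaust}
 \text{for each $\eta>0$ there is $R$ such that $w_i<\eta m_i$ on
 $B_{3r}\setminus V_{i,R}$ for all large $i$.}
\end{equation}
In particular, $Z\cap B_r=\{x_\beta\}\cap B_r$.

\emph{Step 2: no charge between the bubbles.}
For large $R$ and $i$ we have $h_i\ge m_i/2$, and so $\nu_i\le2\mu_i$, on
$B_{3r}\setminus V_{i,R/2}$. Apply \eqref{eq:flux} to a cutoff supported in this
set, equal to $1$ on $B_{2r}\setminus V_{i,R}$, and with gradient at most
$C(m_i/R+1)$. We get
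\begin{equation}\label{eq:neck}
 \limsup_i\nu_i(B_{2r}\setminus V_{i,R})\le C/R .
\end{equation}
With \eqref{eq:bubble}, this also shows that $\nu_i(B_{2r})\le C$ for large $i$.

\emph{Step 3: the remaining energy.}
Write $w_i=w_i'+w_i''$ with $w_i'=G(\nu_i|_{B_{2r}})$. As
$0\le w_i'\le w_i\le m_i$, \eqref{eq:levels} and \eqref{eq:exhaust} give
\begin{equation}\label{eq:wprime}
 \frac1{m_i}\int_X|dw_i'|^2\le C,\qquad
 \lim_{R\to\infty}\limsup_i\frac1{m_i}\int_{B_{2r}\setminus V_{i,R}}|dw_i'|^2=0 .
\end{equation}
The forms $m_i^{-1/2}dw_i''$ are closed, coclosed and bounded in $L^2$ on
$B_{2r}$. A subsequence converges smoothly on $\overline{B_r}$ to a closed and
coclosed form $\alpha$. Since $w_i'$ is bounded in $L^1_\loc$, this is also the
weak limit of $m_i^{-1/2}dw_i$. By \eqref{eq:munu}, \eqref{eq:neck} and
\eqref{eq:wprime}, the total variation of $\mu_i-|\alpha|^2\vol_g$ on
$B_r\setminus V_{i,R}$ tends to zero as $i\to\infty$ and then $R\to\infty$. With
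\eqref{eq:bubble} we conclude that
\[
 \mu_i\wto4\pi\sum_\beta q_\beta\delta_{x_\beta}+|\alpha|^2\,\vol_g
 \qquad\text{on }B_r .
\]
This proves (a) and (b). As $w_i=O(k_i)$ in $L^1_\loc$, it also proves (d).

Finally, suppose that $k_i=O(\sqrt{m_i})$ and $x\notin Z$. The number $\ell$ in
Theorem~\ref{thm:A} tends to zero. On a small fixed ball $B$ about $x$,
Theorem~\ref{thm:A}(c) and \eqref{eq:split} give $|dw_i|\le Ck_i$ and
$\nu_i(B)\to0$. By \eqref{eq:munu}, $\mu_i(B)$ is bounded. So $x\in U$, and
$x\notin S$ by (a). This proves (c).
\end{proof}

%=====================================================================
\section{The gluing construction}\label{sec:gluing}

In this section we prove Theorem~\ref{thm:glue}. Constants may depend on
$\delta$. We rescale by the mass, replacing $h^D,m_j,\omega$ by
$h^D/m,\,m_j/m,\,\omega/m$ without changing notation. Then $\delta\le m_j\le2$,
the radius $r_j$ becomes $L_j:=mr_j$, and $B_j$ has radius $R_j:=L_j^{1/3}$. We
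have $\sum L_j^{-3}=\eps^2$, so all $L_j$ are large and the balls
$B_{2R_j}(p_j)$ are disjoint. Condition (iii) and the constants in
\eqref{eq:basic}, \eqref{eq:hadamard} and Lemma~\ref{lem:hodge} are scale
invariant. The three norms in the theorem are divided by $m^{1/2}$, so we must
bound them by $C\eps$.

\subsection{The approximate solution}

By (i), the form $f=*(dh^D+\omega)$ has periods in $4\pi\Z$ on
$X\setminus\{p_j\}$. So there is a reducible $\SU(2)$ connection $A^D$ there,
with a parallel unit section $n$ and curvature $fn$. Write
$e(A,\Phi)=*F_A-d_A\Phi$. Then $e(A^D,h^Dn)=\omega n$.

Use normal coordinates on $B_{2R_j}(p_j)$, with $r=d(\cdot,p_j)$. There
$|g-g_E|\le Cr^2L_j^{-2}$. Condition (iii), \eqref{eq:hadamard} and interior
gradient estimates for the $G_{p_l}$, $l\neq j$, give
\begin{equation}\label{eq:local}
 h^D=m_j-r^{-1}+\varphi_j,\qquad f=*_Ed(-r^{-1})+\gamma_j,\qquad
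 r^{-1}|\varphi_j|+|d\varphi_j|+|\gamma_j|\le CL_j^{-2}.
\end{equation}
Radial integration from $p_j$ gives a primitive $\alpha_j$ of $\gamma_j$, smooth
off $p_j$, with $|\alpha_j|\le CrL_j^{-2}$. The punctured ball is simply
connected, so we can identify $A^D$ with $A^E+\alpha_jn$ on it. This
identification extends the bundle over $p_j$, as the bundle of the BPS monopole
\eqref{eq:BPS} of mass $m_j$. That monopole is $(A^D,h^Dn)+\zeta_j$, where
\[
 \zeta_j=\big(W-\alpha_jn,\ (m_j\coth m_jr-m_j-\varphi_j)\,n\big).
\]
On $R_j\le r\le2R_j$ we have $|\zeta_j|\le CR_jL_j^{-2}$. Let $\chi_j$ be a
radial cutoff equal to $1$ for $r\le R_j$ and to $0$ for $r\ge2R_j$, and set
\[
 (A^0,\Phi^0):=(A^D,h^Dn)+\sum_j\chi_j\zeta_j,\qquad e^0:=e(A^0,\Phi^0),\qquad
 \Psi:=\frac{\Phi^0}{\max\{|\Phi^0|,\delta/2\}} .
\]

The BPS curvature is at most $Cr^{-2}$, so the error $e_j$ of the BPS monopole
with respect to $g$ is at most $CL_j^{-2}$. On $B_{2R_j}(p_j)$,
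\[
 e^0=(1-\chi_j)\,\omega n+\chi_je_j+\{d\chi_j,\zeta_j\}
 +(\chi_j^2-\chi_j)\{\zeta_j,\zeta_j\}=O(L_j^{-2}).
\]
Elsewhere $e^0=\omega n$. By \eqref{eq:local} and the maximum principle,
$\delta/2\le h^D\le1$ outside the balls $B_{R_j/2}(p_j)$. It follows that
$|\Phi^0|\ge\delta/2$, and so $\Psi=n$, outside the balls $B_{2/\delta}(p_j)$.
Since $R_j^3L_j^{-4}=L_j^{-3}$, we obtain
\begin{equation}\label{eq:error}
 \|e^0-\omega\Psi\|_2\le C\eps,\qquad
 \|e^0\|_\infty+\|\Ric\|_\infty\le C(\eps+m^{-1}).
\end{equation}
The explicit formulas, and gradient estimates for $h^D$, also give
\begin{equation}\label{eq:bounded}
 |\Phi^0|+|d_{A^0}\Phi^0|+|F_{A^0}|\le C,\qquad
 \big\||\Phi^0|-\bar h\big\|_6+\big\||d_{A^0}\Phi^0|-\bar b\big\|_2\le C\eps .
\end{equation}

\subsection{A Hardy inequality}

Write $\nabla=\nabla_{A^0}$. Let $H$ be the completion of the compactly
supported pairs $\xi=(a,\phi)$, consisting of an adjoint valued $1$-form and
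$0$-form, in the norm
\[
 \|\xi\|_H^2=\|\nabla\xi\|_2^2+\|[\Phi^0,\xi]\|_2^2 .
\]
By Kato's inequality, $\|\xi\|_6\le C\|\xi\|_H$. Put
$\xi^\perp=\xi-\langle\xi,\Psi\rangle\Psi$. Let $q=e^{-\delta r}$ on each
$B_{2R_j}(p_j)$, and $q=0$ elsewhere. Then
\begin{equation}\label{eq:q}
 |\nabla\Psi|\le Cq,\qquad |\xi^\perp|\le C|[\Phi^0,\xi]|+Cq|\xi| .
\end{equation}

\begin{lemma}\label{lem:hardy}
We have $\int q|u|^2\le C\|\nabla u\|_2^2$ for real forms $u\in\dot H^1$ and for
$u\in H$. Moreover,
\begin{equation}\label{eq:bilinear}
 \|\xi^\perp\|_2\le C\|\xi\|_H,\qquad
 \|[\xi,\xi']\|_2\le C\|\xi\|_H\|\xi'\|_H ,
\end{equation}
where $[\xi,\xi']$ denotes the tensor of all brackets of components.
\end{lemma}

\begin{proof}
By \eqref{eq:basic}, $Gq(x)\le C\sum_l\min\{1,d(x,p_l)^{-1}\}$. If $p_j$ is
closest to $x$, then $d(x,p_l)\ge d_{jl}/2$. So $Gq\le C$ by (ii). For a
compactly supported function $u$,
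\[
 \int\frac{qu^2}{Gq}=\int\Big\langle dGq,\,d\frac{u^2}{Gq}\Big\rangle
 \le\int|du|^2 .
\]
Kato's inequality gives the first claim, and \eqref{eq:q} then bounds
$\xi^\perp$ in $L^2$. By interpolation, $\|\xi^\perp\|_3\le C\|\xi\|_H$. Finally,
apply H\"older's inequality to
$|[\xi,\xi']|\le C(|\xi^\perp||\xi'|+|\xi||\xi'^\perp|)$.
\end{proof}

\subsection{The linearized equation}

We have $e\big((A^0,\Phi^0)+\xi\big)=e^0+\mathcal L\xi+Q(\xi)$, where
\[
 \mathcal L(a,\phi)=*d_{A^0}a-d_{A^0}\phi+[\Phi^0,a],\qquad
 Q(a,\phi)=\tfrac12*[a\wedge a]-[a,\phi].
\]

\begin{proposition}\label{prop:linear}
If $\eps_0$ is small and $m_0$ is large, then the operator
\[
 \widetilde{\mathcal L}\colon H\oplus\cH\to L^2,\qquad
 (\xi,\omega')\mapsto\mathcal L\xi+\omega'\Psi,
\]
has a right inverse of norm at most $C$.
\end{proposition}

\begin{proof}
Let $\mathcal D(a,\phi)=(\mathcal L(a,\phi),\,-d_{A^0}^*a+[\Phi^0,\phi])$ and
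$P=\nabla^*\nabla-(\operatorname{ad}\Phi^0)^2$. The Weitzenb\"ock formulas are
\begin{align*}
 \mathcal D\mathcal D^*&=P+\{\Ric,\cdot\}+\{e^0,\cdot\},\\
 \mathcal D^*\mathcal D&=P+\{\Ric,\cdot\}+\{*F_{A^0}+d_{A^0}\Phi^0,\cdot\}.
\end{align*}
By the second formula, \eqref{eq:bounded} and completeness of $X$, if $\xi$ and
$\mathcal D\xi$ lie in $L^2$, then $\xi\in H$ and
$\|\xi\|_H\le C(\|\mathcal D\xi\|_2+\|\xi\|_2)$.

Let $0<\lambda<1$ be a constant to be chosen. In this proof $C$ is independent
of $\lambda$. By \eqref{eq:error} we may assume $|e^0|+|\Ric|\le\lambda^3$. The
self-adjoint operator $T=\lambda^2(P+\lambda^2)^{-1}$ on $1$-forms satisfies
\begin{equation}\label{eq:T}
 \|T\psi\|_2\le\|\psi\|_2,\qquad\|T\psi\|_H\le\lambda\|\psi\|_2 .
\end{equation}
Put $\mathcal S=\lambda^{-2}\mathcal D^*T$. The two formulas give
\begin{equation}\label{eq:S}
 \|\mathcal L\mathcal S\psi-(\psi-T\psi)\|_2\le C\lambda\|\psi\|_2,\qquad
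 \|\mathcal S\psi\|_H\le C\lambda^{-1}\|\psi\|_2 .
\end{equation}

Let $\|\psi\|_2=1$. The remainder $T\psi$ is nearly abelian: if
$\beta=\langle T\psi,\Psi\rangle$, then $\|T\psi-\beta\Psi\|_2\le C\lambda$ by
\eqref{eq:bilinear} and \eqref{eq:T}. Write $\beta=*d\alpha-d\varphi+\omega'$ as
in Lemma~\ref{lem:hodge}, and let $u=(\alpha,\varphi)$. Since $[\Phi^0,\Psi]=0$,
\[
 \mathcal L(u\Psi)+\omega'\Psi=\beta\Psi+\psi',\qquad
 |\psi'|\le C|\nabla\Psi||u|\le Cq|u| .
\]
Lemma~\ref{lem:hardy} gives $\|u\Psi\|_H+\|\psi'\|_2\le C$. The error $\psi'$
need not be small, but $T\psi'$ is. Indeed, for $\|\psi''\|_2=1$,
\[
 \langle T\psi',\psi''\rangle=\langle\psi',T\psi''\rangle
 \le C\Big(\int q|u|^2\Big)^{1/2}\Big(\int q|T\psi''|^2\Big)^{1/2}\le C\lambda ,
\]
by Lemma~\ref{lem:hardy} and \eqref{eq:T}. Therefore
$\xi=\mathcal S(\psi-\psi')+u\Psi$ satisfies, by \eqref{eq:S},
\[
 \|\widetilde{\mathcal L}(\xi,\omega')-\psi\|_2\le C\lambda,\qquad
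 \|\xi\|_H+\|\omega'\|_2\le C\lambda^{-1}.
\]
Fix $\lambda$ so that $C\lambda\le\frac12$, and iterate. Every $\psi$ then has a
preimage of controlled norm, and we take the right inverse
$\mathcal R=\widetilde{\mathcal L}^*(\widetilde{\mathcal L}\widetilde{\mathcal L}^*)^{-1}$
of least norm.
\end{proof}

\subsection{The exact solution}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Write $(\xi,\omega')=\mathcal R\psi$ and consider the equation
$\psi=-(e^0-\omega\Psi)-Q(\xi)$. By \eqref{eq:error} and \eqref{eq:bilinear},
its right side is a contraction of a ball of radius $C\eps$ in $L^2$. The fixed
point gives $(A,\Phi)=(A^0,\Phi^0)+\xi$ and $\hat\omega=\omega-\omega'$ with
\[
 *F_A-d_A\Phi=\hat\omega\Psi,\qquad\|\xi\|_H+\|\hat\omega-\omega\|_2\le C\eps .
\]

Suppose that $\hat\omega=0$. Then $(A,\Phi)$ is a $W^{1,2}_\loc$ solution, so it
is gauge equivalent to a smooth one; see \cite{Uhl82} and
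\cite[Chapter V]{JT80}. By \eqref{eq:bilinear}, $F_A$ and $d_A\Phi$ depend
continuously in $L^2$ on $\xi\in H$, and
$\|d_A\Phi-d_{A^0}\Phi^0\|_2+\|\Phi-\Phi^0\|_6\le C\eps$. With
\eqref{eq:bounded} this proves (b), and shows that the energy is finite and the
rescaled mass is one. The integral in \eqref{eq:charge} is unchanged by
compactly supported perturbations, and hence by all $\xi\in H$. For
$(A^0,\Phi^0)$ it equals $\lim_R\int_{N_R}h^Df$. This limit is $4\pi k$, because
$\int_{N_R}f=4\pi k$, $1-h^D=O(\rho^{-1})$, and $f$ is square integrable on the
end. So the charge is $k$.

By Lemma~\ref{lem:grad} and \eqref{eq:bounded}, the function $|\Phi|-|\Phi^0|$ is
$C$-Lipschitz. Its $L^6$ norm is at most $C\eps$, so it is uniformly
$O(\eps^{2/3})$. This gives the lower bound in (a). To find the zeros, fix a
large $R$ depending only on $\delta$. Let $\chi$ be a smooth radial cutoff equal
to $1$ on $B_R(p_j)$, supported in $B_{2R}(p_j)$, with $|d\chi|\le2/R$. For small
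$\eps_0$, the integral $\int\chi\,d\nu=-\int|\Phi|\Delta\chi$ is close to its
value for the BPS monopole, and the same holds with $2R$ in place of $R$. Hence
$\int\chi\,d\nu\ge2\pi$ and $\nu(B_{2R}(p_j))\le5\pi$. If there were no zero in
$B_{2/\delta}(p_j)$, then \eqref{eq:flux} would give $2\pi\le20\pi/(\delta R)$,
which is false for large $R$. This proves (a).

It remains to treat a family with parameter $\theta$. Let
$X'=X\setminus\bigcup B_j'$. On a neighbourhood of $\overline{X'}$, the periods
of $f_\theta-f_0$ are continuous in $\theta$ and lie in $4\pi\Z$, so they vanish.
By cutting off a primitive on a collar of each $\partial B'_j$, we extend
$(f_\theta-f_0)|_{X'}$ to a smooth closed form on $X$, continuous in $\theta$ in
$L^2\cap C^\infty_\loc$. This form is exact, since $H^2(X)$ injects into
$H^2(X')$. Let $\alpha_\theta$ be its primitive from Lemma~\ref{lem:hodge}, and
take $A^D_\theta=A^D_0+\alpha_\theta n$ on $X'$.

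The parameter space is contractible. So the frames and identifications used
inside the $B_j'$ can be chosen continuously, and the resulting bundles can be
identified with one another by maps equal to the identity over $X'$. Then
$(A^0_\theta,\Phi^0_\theta)-(A^0_0,\Phi^0_0)$ is continuous in $C^\infty_\loc$,
and equals $(\alpha_\theta,h^D_\theta-h^D_0)\,n$ on $X'$. It is therefore
continuous in $H$. By \eqref{eq:bilinear}, the space $H$ does not depend on
$\theta$, while its inner product, the operator $\widetilde{\mathcal L}$ and the
error $e^0-\omega\Psi\in L^2$ vary continuously. So do $\mathcal R$, the fixed
point, and $\hat\omega$.
\end{proof}

%=====================================================================
\section{Convergence as measures}\label{sec:measures}

\begin{proof}[Proof of Theorem~\ref{thm:C}\textup{(a)}]
The functions $v_i=G(\nu_i/a_i)$ are superharmonic and bounded in $L^1_\loc$,
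hence precompact in $W^{1,1}_\loc$. If $\kappa>0$, they take values in $[0,1]$.
If $\kappa<\infty$, the measures $\nu_i/a_i$ have bounded total masses
$4\pi k_i/a_i$, and a subsequence converges to some $\sigma$. As $Gf$ vanishes at
infinity for $f\in C_c^\infty$, we get $v=G\sigma$. Thus
$v\in\mathcal P_\kappa$ in all cases. The limit of $\mu_i/a_i$ is given by
Lemma~\ref{lem:compare} if $\kappa=0$. If $\kappa>0$, then \eqref{eq:munu} reads
$\mu_i/m_i=\Delta(v_i-\frac12v_i^2)$, and we pass to the limit.
\end{proof}

We turn to part (b). Fix the sequences $m_i$ and $k_i$. Call $v$
\emph{attained} if (b) holds for $v$ and the sets $\Phi_i^{-1}(0)$ converge
locally to $\supp\Delta v$.

\begin{proposition}\label{prop:smooth}
Let $\sigma\ne0$ have a nonnegative density in $C_c^\infty(X)$. Suppose that
$\sigma(X)<4\pi\lim k_i/a_i$ and, if $\kappa>0$, that $\sup G\sigma<1$. Then
$G\sigma$ is attained.
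\end{proposition}

\begin{proof}
Constants may depend on $\sigma$, and we omit the index $i$ where possible. Put
$k'=\lfloor a\sigma(X)/4\pi\rfloor$. Then $k'\to\infty$, and $k'\le k$ and
$k'\le Cm$ for large $i$.

\emph{Step 1: the points.}
There are $x_1,\dots,x_{k'}\in\supp\sigma$, at mutual distances at least
$ck'^{-1/3}$, with $4\pi a^{-1}\sum\delta_{x_j}\wto\sigma$. To see this, take a
maximal $ck'^{-1/3}$-separated subset of $X$. Divide the set where the density is
positive, up to a null set, into finitely many open sets $V$ of diameter at most
$\eta$. If $c$ is small in terms of $\sigma$ alone, then for large $i$ each $V$
contains more than $k'\sigma(V)/\sigma(X)+1$ of the separated points. Select
$k'\sigma(V)/\sigma(X)$ of them, rounded up or down so that the total is $k'$.
Then let $\eta\to0$ slowly with $i$.

For $\theta\in\cH$ with $\|\theta\|_2\le s:=k'^{-1/2}$, put
\[
 p_j(\theta)=\exp_{x_j}(\theta^\sharp),\qquad j\le k'.
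\]
These points have the same separation and limiting distribution. At most $Ck'r^3$
of them lie within distance $r$ of a given one, not counting that one. So, for
sums over $l\le k'$ with $l\ne j$,
\[
 \sum\big(d_{jl}^{-1}+d_{jl}^{-2}\big)\le Ck',\qquad
 \sum_{d_{jl}<r}d_{jl}^{-1}\le Ck'r^2,\qquad
 \frac{4\pi}a\sum G(p_j,p_l)=G\sigma(x_j)+o(1),
\]
uniformly in $j$ and $\theta$. Take $r_j=ck'^{-1/2}$ for $j\le k'$.

For $j>k'$, first choose $r_j$ so large that
$\sum_{j>k'}(mr_j)^{-3}\le m^{-3}$. Then choose the points $p_j$, independent of
$\theta$, far out on the end and far from one another. We can arrange that they
satisfy (ii), and (iii) for every $\omega$ with $\|\omega\|_2\le m$; that they add
at most $1$ to the sums for $j\le k'$; that $\sum_{j>k'}G_{p_j}\to0$ locally
uniformly; and that the balls $B_{3r_j}(p_j)$ are embedded, disjoint, and leave
every compact set as $i\to\infty$.

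Let $\omega_\theta\in\cH$ be smooth in $\theta$, with $-\omega_\theta/4\pi$
representing $\sum_{j\le k}\ab(p_j(\theta))$. As $\cH/\Lambda$ is compact, we may
assume $\|\omega_0\|_2\le C$, and then $\|\omega_\theta\|_2\le Ck'^{1/2}$. For
large $i$ these data are $\delta$-admissible, with $\delta$ independent of $i$
and $\theta$, and
\[
 \eps^2\le Ck'^{5/2}m^{-3}\to0,\qquad m^{1/2}\eps\le Ck'^{1/4}.
\]
Theorem~\ref{thm:glue} provides a continuous map
$\theta\mapsto\hat\omega_\theta$.

\emph{Step 2: the obstruction.}
If $\cH=0$ there is nothing to do. Otherwise, the quadratic form
$\int|\theta|^2d\sigma$ on $\cH$ is positive definite by unique continuation. So
$\sum_{j\le k'}|\theta(x_j)|^2\ge ck'\|\theta\|_2^2$ for large $i$. By
Lemma~\ref{lem:abel},
\begin{equation}\label{eq:degree}
 \langle\hat\omega_\theta,\theta\rangle\le\langle\omega_0,\theta\rangle
 -4\pi\sum_{j\le k'}|\theta(x_j)|^2+Ck'\|\theta\|_2^3+Cm^{1/2}\eps\|\theta\|_2 .
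\end{equation}
On the sphere $\|\theta\|_2=s$, the right side is at most $-c+Ck'^{-1/4}<0$. By
Brouwer's theorem, $\hat\omega_\theta=0$ for some $\theta$. This gives a monopole
of mass $m$ and charge $k$.

\emph{Step 3: convergence.}
By \eqref{eq:local}, $|\bar h-h^D|\le C/d(\cdot,p_j)$ on $B_j$. So the $L^1$ norm
of $\bar h-h^D$ on a compact set is eventually at most
$C\sum_{j\le k'}r_j^2\le C$. Since $m^{1/2}\eps=o(a)$,
Theorem~\ref{thm:glue}(b) shows that $v_i\to G\sigma$ in $L^1_\loc$, and hence in
$W^{1,1}_\loc$. By Theorem~\ref{thm:glue}(a), the zero sets converge locally to
$\supp\sigma$, and $h_i\ge\delta m_i/4$ on any $V\Subset X\setminus\supp\sigma$
for large $i$. As $0\le w_i\le m_i$, we have $\nu_i(V)\le C_Vm_i$. By
Corollary~\ref{cor:decay}, $\nu_i$ is exponentially small in $m_i$ on compact
subsets of $V$. The derivatives of its density grow at most polynomially, by
Lemma~\ref{lem:grad}. Interpolation gives $\Delta v_i\to0$ in
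$C^\infty_\loc(V)$, so $v_i\to G\sigma$ in $C^\infty_\loc(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}\textup{(b)}]
Suppose that the $v^n$ are attained, that $v^n\to v$ in $L^1_\loc$, and that
$\supp\Delta v^n\to\supp\Delta v$ locally. Then $v^n\to v$ smoothly on compact
subsets of $X\setminus\supp\Delta v$, and a diagonal argument shows that $v$ is
attained. We apply this observation three times.

First let $v=G\sigma\in\mathcal P_\kappa$, with $\sigma\ne0$ compactly supported.
Put $\sigma_n=(1-\frac1n)\chi^ne^{-t_n\Delta}\sigma$. Here $0\le\chi^n\le1$ is
smooth, equals $1$ near $\supp\sigma$, and is supported within $1/n$ of it; and
$t_n\to0$ so fast that $\sigma_n\wto\sigma$. We have $\sigma_n(X)<\sigma(X)$ and
\[
 G\sigma_n\le\Big(1-\frac1n\Big)\int_{t_n}^\infty e^{-t\Delta}\sigma\,dt
 \le\Big(1-\frac1n\Big)G\sigma .
\]
So Proposition~\ref{prop:smooth} applies to $\sigma_n$, and $v$ is attained.

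Next let $v=G\sigma$ be any potential in $\mathcal P_\kappa$. If $\sigma\ne0$,
approximate it by the measures $\chi_R\sigma$. If $\sigma=0$, use smaller and
smaller smooth measures whose supports go to infinity. This finishes the case
$\kappa<\infty$.

Finally, let $v\in\mathcal P_\infty$ and fix $x\in X$. The superharmonic
functions $v^n=\min\{v,nG_x\}$ tend to zero at infinity, so they are potentials
in $\mathcal P_\infty$. On any compact set they equal $v$ for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Every limit of $|\Phi_i|/m_i$ is subharmonic with values in $[0,1]$, and
Theorem~\ref{thm:C}(b) with $\kappa=\infty$ gives the converse. If the second
assertion failed, there would be $k_i,m_i\to\infty$ for which no monopole exists.
Along a subsequence $k_i/m_i$ converges in $[0,\infty]$, which contradicts
Theorem~\ref{thm:C}(b).
\end{proof}

%=====================================================================
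\section{The limits of bounded charge}\label{sec:abel}

Let $\ab_k\colon X^k\to\cH/\Lambda$ be the map $(p_j)\mapsto\sum\ab(p_j)$. By
Lemma~\ref{lem:abel}, it is a submersion at $(p_j)$ exactly when no nonzero
element of $\cH$ vanishes at all the $p_j$. We call a zero of $\ab_k$ with this
property \emph{regular}. The next lemma allows a bounded number of escaping
monopoles to make any zero regular.

\begin{lemma}\label{lem:far}
Suppose that $b:=b_2(X)>0$. There is $M$ such that, for every $R$, the map
$\ab_M$ has a regular zero in $\{\rho>R\}^M$.
\end{lemma}

\begin{proof}
Far out on the end, lift $\ab$ to a map into $\cH$ tending to zero. The functions
$\varphi=\langle\ab,\beta\rangle$, $\beta\in\cH$, form a $b$-dimensional space
$\mathcal V$. They are $O(\rho^{-1})$ and satisfy $d\varphi=\beta$. So they are
harmonic and have zero flux through $N_r$.

We first prove a doubling estimate, using Almgren's frequency function as in
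\cite{GL86}. For $0\ne\varphi\in\mathcal V$ and large $r$, put
\[
 I(r)=\int_{N_r}\varphi^2|d\rho|,\qquad
 E(r)=\int_{\{\rho>r\}}|d\varphi|^2=-\int_{N_r}\varphi\,\varphi_{\mathsf n},
\]
where $\varphi_{\mathsf n}$ is the derivative along $\nabla\rho/|d\rho|$. Both
are positive, by unique continuation. Differentiating $I$, and applying the
Rellich identity on $\{\rho>r\}$ to the field $Y=\rho\nabla\rho/|d\rho|^2$, for
which $\nabla Y=\mathrm{id}+O(\rho^{-\tau})$, we get
\[
 I'=\frac{2+O(r^{-\tau})}r\,I-2E,\qquad
 E'=\frac{1+O(r^{-\tau})}r\,E-2\int_{N_r}\frac{\varphi_{\mathsf n}^2}{|d\rho|}.
\]
The last integral is at least $E^2/I$. Hence $(\log(rE/I))'\le Cr^{-1-\tau}$. As
$\mathcal V$ is finite dimensional, it follows that $rE/I\le C$, and so
$|(\log I)'|\le C/r$, uniformly in $\varphi$.

Choose bases of $\mathcal V$ which are orthonormal for the quadratic forms
$R^{-2}I(R)$, and rescale the metric by $R^{-2}$. By the doubling estimate, along
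a sequence $R\to\infty$ they converge in $C^\infty_\loc$ to harmonic functions
$\psi_1,\dots,\psi_b$ on the cone, orthonormal on $\{1\}\times N$. Comparison with
$(\rho/R)^{-1/2}$, which is superharmonic far out, shows that the $\psi_l$ decay
at infinity. They have zero flux, so their means over $\{r\}\times N$ are
constant in $r$, and hence zero. Thus every nontrivial linear combination of the
$\psi_l$ changes sign.

We finish with an argument of the kind used for averaging sets in \cite{SZ84}.
Let $\psi=(\psi_1,\dots,\psi_b)$. The values of $\psi$ generate $\R^b$ as a
convex cone, and the images of $d\psi$ span $\R^b$. So the map
$(y_1,\dots,y_b)\mapsto\sum\psi(y_l)$ is a submersion at some point; let $u$ be
its value there. Write $-u=\sum t_l\psi(x_l)$ with $t_l\ge0$. For large integers
$j$, the vector $u_j=-j^{-1}\sum\lfloor jt_l\rfloor\psi(x_l)$ is close to $u$, so
it is the value of this map at a regular point $(y'_l)$. Take $j$ copies of each
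$y_l'$ and $\lfloor jt_l\rfloor$ copies of each $x_l$. This is a tuple, of some
length $M$, at which the sum of the values of $\psi$ has a regular zero. Regular
zeros persist under $C^1$-small perturbations. Hence $\ab_M$ has regular zeros
with all entries at distance comparable to $R$, for all large $R$ in our
sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
(a) Pass to a subsequence along which each of the zeros $z_j$ of
Theorem~\ref{thm:A} converges or goes to infinity. By Theorem~\ref{thm:A}(b), the
finite limits form $D$. Let $\Sigma$ and $\beta_\Sigma$ be as in the proof of
Lemma~\ref{lem:abel}, with $\supp\beta_\Sigma$ disjoint from $\supp D$. By
\eqref{eq:thooft}, for large $i$,
\[
 \int\beta_\Sigma\wedge(*dh_i-J_i)\in4\pi\Z .
\]
On $\supp\beta_\Sigma$ we have $dh_i\to-4\pi\sum K_xdG_x$ by
Theorem~\ref{thm:A}(c), and $J_i\to0$ in $L^1$ by \eqref{eq:J} and
\eqref{eq:split}. So $\sum K_x{*dG_x}$ has integer periods. This means that
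$\sum K_x\ab(x)=0$.

(b) We first realize $4\pi\sum\delta_{x_j}$ when $(x_1,\dots,x_k)$ is a regular
zero of $\ab_k$ with distinct entries. Use the points
$p_j(\theta)=\exp_{x_j}(\theta^\sharp)$, $\|\theta\|_2\le m^{-1/2}$, with
$\omega_0=0$ and fixed small radii $r_j$. These data are $\frac12$-admissible for
large $m$, and $m^{1/2}\eps\le C/m$, with constants depending on the $x_j$. When
$\|\theta\|_2=m^{-1/2}$, the right side of \eqref{eq:degree} is at most
$-cm^{-1}+Cm^{-3/2}<0$. So $\hat\omega_\theta=0$ for some $\theta$. The zero sets
of the resulting monopoles converge to $\{x_1,\dots,x_k\}$, and
Theorem~\ref{thm:A}(a),(b) gives $\mu_i\wto4\pi\sum\delta_{x_j}$.

By a diagonal argument, it remains to approximate $D$ weakly by such sums
$\sum\delta_{x_j}$. If $b_2(X)=0$, split the multiple points of $D$ and send the
other $k-\sum K_x$ points to infinity. Otherwise put $k_X=3M$ and fix a large
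$R$. List the points of $D$ with multiplicity, followed by three copies of a
regular zero of $\ab_M$ in $\{\rho>R\}^M$. Add the remaining points so far out
that their contribution to $\ab_k$ is cancelled by a slight motion of the first
copy. We obtain a zero of $\ab_k$ near which $\ab_k$ remains a submersion when
any two coordinates are frozen, because one of the three copies is left free.
Near this point, $\ab_k^{-1}(0)$ is therefore a manifold which projects
submersively onto every pair of coordinates. So the regular zeros with distinct
entries are dense in it. Letting $R\to\infty$ gives the required approximation.
\end{proof}

%=====================================================================
\begin{thebibliography}{HHM04}

\bibitem[Bol06]{Bol06} S.~Bolognesi, \emph{Multi-monopoles and magnetic bags},
Nuclear Phys. B \textbf{752} (2006), 93--123.

\bibitem[BRV15]{BRV15} A.~Bondarenko, D.~Radchenko and M.~Viazovska,
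\emph{Well-separated spherical designs}, Constr. Approx. \textbf{41} (2015),
93--112.

\bibitem[Fad23]{Fad23} D.~Fadel, \emph{Asymptotics of finite energy monopoles on
AC $3$-manifolds}, J. Geom. Anal. \textbf{33} (2023); arXiv:2112.00063.

\bibitem[Fad26]{Fad26} D.~Fadel, \emph{The large mass limit of monopoles: abelian
limits and Dirac singularities}, arXiv:2607.29667.

\bibitem[FO19]{FO} D.~Fadel and G.~Oliveira, \emph{The limit of large mass
monopoles}, Proc. Lond. Math. Soc. \textbf{119} (2019). References are to the
corrected version arXiv:1803.04117v5.

\bibitem[Flo95]{Flo95} A.~Floer, \emph{Monopoles on asymptotically flat
manifolds}, The Floer Memorial Volume, Progr. Math. 133, Birkh\"auser, 1995.

\bibitem[GL86]{GL86} N.~Garofalo and F.-H.~Lin, \emph{Monotonicity properties of
variational integrals, $A_p$ weights and unique continuation}, Indiana Univ.
Math. J. \textbf{35} (1986), 245--268.

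\bibitem[HPS12]{HPS12} D.~Harland, S.~Palmer and C.~S\"amann, \emph{Magnetic
domains}, arXiv:1204.6685.

\bibitem[HHM04]{HHM04} T.~Hausel, E.~Hunsicker and R.~Mazzeo, \emph{Hodge
cohomology of gravitational instantons}, Duke Math. J. \textbf{122} (2004),
485--548.

\bibitem[Hit01]{Hit01} N.~Hitchin, \emph{Lectures on special Lagrangian
submanifolds}, AMS/IP Stud. Adv. Math. 23, Amer. Math. Soc., 2001, 151--182.

\bibitem[JT80]{JT80} A.~Jaffe and C.~H.~Taubes, \emph{Vortices and monopoles},
Birkh\"auser, 1980.

\bibitem[Oli16]{Oli16} G.~Oliveira, \emph{Monopoles on AC $3$-manifolds},
J. Lond. Math. Soc. \textbf{93} (2016); arXiv:1412.2252.

\bibitem[SZ84]{SZ84} P.~D.~Seymour and T.~Zaslavsky, \emph{Averaging sets: a
generalization of mean values and spherical designs}, Adv. Math. \textbf{52}
(1984), 213--240.

\bibitem[SW26]{SW26} W.~Sun and W.~Wang, \emph{Bolognesi's conjecture for
nonnegative-charge iterated magnetic bags}, arXiv:2611.34557.

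\bibitem[Tau83]{Tau83} C.~H.~Taubes, \emph{Stability in Yang--Mills theories},
Comm. Math. Phys. \textbf{91} (1983), 235--263.

\bibitem[Tau14]{Tau14} C.~H.~Taubes, \emph{Magnetic bag like solutions to the
$\SU(2)$ monopole equations on $\R^3$}, Comm. Math. Phys. \textbf{330} (2014);
arXiv:1302.5314.

\bibitem[tH74]{tH74} G.~'t~Hooft, \emph{Magnetic monopoles in unified gauge
theories}, Nuclear Phys. B \textbf{79} (1974), 276--284.

\bibitem[Uhl82]{Uhl82} K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on
curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem[vC09]{vC09} C.~van~Coevering, \emph{Regularity of asymptotically conical
Ricci-flat K\"ahler metrics}, preprint, 2009.

\end{thebibliography}

\end{document}
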